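# Space Complexity of $\ell_p$ Subspace Sketches

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $\ell_p$ subspace sketch compresses a matrix $A$ with $d$ columns so that $\|Ax\|_p^p$ can be estimated within a factor $1\pm\varepsilon$. Li, Wang and Woodruff asked how many bits this takes. The answer is known for $1\le p\le2$, but for $p>2$ the joint dependence on $d$ and $\varepsilon$ has been open. We determine it up to logarithmic factors for every constant $p>2$.

- If $p$ is not an even integer and $d\ge4\log_2(1/\varepsilon)$, the space is $\tilde\Theta(d^{p/2}/\varepsilon^2)$ when each query must succeed separately. It is $\tilde\Theta(d^{p/2+1}/\varepsilon^2)$ when all queries must succeed at once.
- If $p$ is even, the two answers are $\tilde\Theta(\min\{d^{p/2}/\varepsilon^2,\ d^{(p+1)/2}/\varepsilon,\ d^p\})$ and $\tilde\Theta(\min\{d^{p/2+1}/\varepsilon,\ d^p\})$.

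Three of the four bounds require new compression schemes. All four lower bounds come from one construction and, like the clustering bound of Zhu, Tian, Huang and Huang, rest on a counting argument.

## 1 Introduction

Sums of powers of linear forms are basic objects in numerical linear algebra. Given $A\in\mathbb R^{n\times d}$ with rows $a_1,\dots,a_n$, let
$$F_A(x):=\|Ax\|_p^p=\sum_{i=1}^n|\langle a_i,x\rangle|^p .$$
This function encodes the loss of $\ell_p$ regression. For a unit vector $x$, it is also the cost of fitting the hyperplane $x^\perp$ to the rows.

When $n$ is large, one would like to discard $A$ and keep a summary of $F_A$. There are two standard approaches. Row sampling keeps a coreset of $\tilde O(d^{p/2}/\varepsilon^2)$ weighted rows for $p>2$ [BLM89, WY23]. Linear sketching keeps a few random combinations of rows and runs a frequency moment estimator on them [GW18].

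Neither approach tells us how small an arbitrary summary can be. Li, Wang and Woodruff [LWW21] named this the *subspace sketch problem* and made its bit complexity their central question. They settled the single-query version for $p<2$, and Li [Li26] recently settled the all-queries version for $1\le p<2$. For $p>2$, their bounds match for constant $\varepsilon$ but leave polynomial gaps in general. They also ask explicitly what happens for even $p$ and small $\varepsilon$.

For Euclidean clustering with constantly many centers in high dimension, Zhu, Tian, Huang and Huang [ZTHH24] proved that no summary improves on a stored coreset. We ask the same here: "Is a coreset the shortest description of $F_A$, and if not, what is?" The answer depends both on the parity of $p$ and on how many queries must succeed.

### 1.1 Problem Definition and Our Results

Throughout, $p>2$ is a constant and $A$ has integer entries in $[-\Delta,\Delta]$. The notation $\tilde O,\tilde\Omega,\tilde\Theta$ hides factors that are polylogarithmic in $nd\Delta/\varepsilon$.

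**Definition 1.1 (Space complexity of subspace sketches).** A scheme of size $S$ encodes $A$ as a random string of $S$ bits. From this string, a decoder computes a value $Q(x)$ for any $x\in\mathbb R^d$.

- The scheme is *for-each* if, for every $A$ and $x$, we have $Q(x)\in(1\pm\varepsilon)F_A(x)$ with probability at least $0.9$.
- It is *for-all* if, for every $A$, with probability at least $0.9$ this holds for all $x$ simultaneously.

We write $\mathrm{sc}_{\rm each}$ and $\mathrm{sc}_{\rm all}$ for the least possible $S$, as functions of $n,\Delta,d,\varepsilon$.

Table 1 compares our results with the earlier bounds.

| Model | Previous lower bound | Previous upper bound | Tight bound (this paper) |
|---|---|---|---|
| for-each, $p$ not even | $d^{p/2}+d/\varepsilon^2$ | $d^{p/2}\min\{\varepsilon^{-4+4/p},\,d/\varepsilon^2\}$ | $d^{p/2}/\varepsilon^2$ |
| for-all, $p$ not even | $d^{p/2+1}+d^2/\varepsilon^2$ | $d^{p/2+1}/\varepsilon^2$ | $d^{p/2+1}/\varepsilon^2$ |
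| for-each, $p$ even | $d^{p/2}$ | $\min\{d^{p/2}/\varepsilon^2,\,d^p\}$ | $\min\{d^{p/2}/\varepsilon^2,\,d^{(p+1)/2}/\varepsilon,\,d^p\}$ |
| for-all, $p$ even | $d^{p/2+1}$ | $\min\{d^{p/2+1}/\varepsilon^2,\,d^p\}$ | $\min\{d^{p/2+1}/\varepsilon,\,d^p\}$ |

*Table 1: Bits of space, up to logarithmic factors. The first two rows assume $d\ge4\log_2(1/\varepsilon)$. Section 1.3 gives the sources of the earlier bounds.*

**Space upper bounds.** We begin with the compression schemes.

**Theorem 1.2 (Space upper bounds).** Let $0<\varepsilon<1/2$.

1. For every $p>2$, $\ \mathrm{sc}_{\rm each}=\tilde O(d^{p/2}/\varepsilon^2)$ and $\mathrm{sc}_{\rm all}=\tilde O(d^{p/2+1}/\varepsilon^2)$.
2. For even $p$, $\ \mathrm{sc}_{\rm each}=\tilde O(\min\{d^{(p+1)/2}/\varepsilon,\ d^p\})$ and $\mathrm{sc}_{\rm all}=\tilde O(\min\{d^{p/2+1}/\varepsilon,\ d^p\})$.

The proof is in Section 3. The for-all bound in part 1 and the bound $d^p$ are known, and we include them for completeness.

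**Space lower bounds.** Each of these schemes is optimal in its range.

**Theorem 1.3 (Space lower bounds).** There are $\varepsilon_0,C>0$, depending only on $p$, such that the following holds for $\varepsilon\le\varepsilon_0$, $d\ge2$ and $n,\Delta\ge(d/\varepsilon)^C$.

1. For every $p>2$,
$$\mathrm{sc}_{\rm each}=\Omega\!\left(\frac{\min\{d^{p/2}/\varepsilon^2,\ d^{(p+1)/2}/\varepsilon,\ d^p\}}{\log(d/\varepsilon)}\right),\qquad \mathrm{sc}_{\rm all}=\Omega\!\left(\min\Big\{\frac{d^{p/2+1}}{\varepsilon},\ d^p\Big\}\right).$$
2. If $p$ is not an even integer and $d\ge4\log_2(1/\varepsilon)$, then
$$\mathrm{sc}_{\rm each}=\Omega\!\left(\frac{d^{p/2}}{\varepsilon^2\log^{6p+1}(1/\varepsilon)\,\log(d/\varepsilon)}\right),\qquad \mathrm{sc}_{\rm all}=\Omega\!\left(\frac{d^{p/2+1}}{\varepsilon^2\log^{6p+1}(1/\varepsilon)}\right).$$

These bounds hold even if the encoder and decoder share unlimited randomness.

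The proof is in Section 4. Part 2 needs some lower bound on $d$, because the exponent of $1/\varepsilon$ is smaller in fixed dimension [LLW23].

Together, the theorems show that a sampled coreset is an optimal for-all sketch when $p$ is not even. For even $p$, storing the sample wastes a factor of $1/\varepsilon$ or more. In the for-each model with even $p$, the dependence on $\varepsilon$ changes twice, at $\varepsilon\approx d^{-1/2}$ and at $\varepsilon\approx d^{-(p-1)/2}$.

**Application: streaming subspace embeddings.** For non-even $p>2$, the known $\tilde O(d^{p/2+1}/\varepsilon^2)$-bit streaming algorithms are optimal in $d$ and $\varepsilon$ jointly (Section 5).

### 1.2 Technical Overview

The lower bound in [ZTHH24] has three parts. Random subspaces have large principal angles, which yields a hard family in which every point carries $\Omega(d)$ bits. A query along a well-chosen signed sum of $m$ points then changes a cost of order $m$ by order $\sqrt m$. Finally, many copies of the instance are placed far apart. Our for-all bounds keep the aim of making every row carry about $d$ bits, and the other two parts have loose analogues for linear queries.

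**Copies in nearly orthogonal subspaces.** Translating a copy does not hide it from a linear query, and exactly orthogonal copies number at most $d$. We instead place $J\approx d^{p/2}$ groups of $m$ rows in independent random subspaces. A query aimed at one group has inner product about $d^{-1/2}$ with a row of another group. The other groups therefore add $Jm\,d^{-p/2}\approx m$ to the cost, which we can afford. Nearly orthogonal rows also underlie the constant-accuracy bounds of [LWW21].

**Lemma 4.3: Reading a payload through the interference.** The contribution of the other groups is still far larger than the signal $\sqrt m$, so it has to cancel. We append a symmetric random *payload* vector to each row and subtract the answers to two queries $(y,\eta)$ and $(y,-\eta)$. Every other row then contributes an independent term of mean zero. What remains is the inner product of $\eta$ with a signed combination of the payloads in the target group.

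A for-each sketch reveals this combination one coordinate at a time. A for-all sketch can be queried along the combination itself, which increases the signal by a factor $\sqrt d$. Reading a payload from a derivative of $F_A$ is an idea of Li [Li26], who applies it to a single group.

**Lemma 4.2: The role of parity.** The coefficients of these combinations form a kernel matrix. For non-even $p$, it has many large eigenvalues already when the groups have logarithmic dimension. Each group can then hold $m\approx\varepsilon^{-2}$ rows. For even $p$ this fails, and we use groups of two rows and take more groups.

**Upper bounds.** Applying a moment sketch to a coreset pays for accuracy twice. We instead average $\tilde O(\varepsilon^{-2})$ copies of a coarse estimator whose bias is negligible. It combines precision sampling [AKO11], CountSketch [CCF04] and Ganguly's Taylor polynomial estimator [Gan15].

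For even $p$, the function $F_A$ is given by a tensor. We approximate this tensor by a few rank-one terms. We then either sketch the remainder or reduce it greedily using terms of both signs.

### 1.3 Other Related Work

**Subspace sketches.** The earlier lower bounds in Table 1 are from [LWW21], except for $d^2/\varepsilon^2$, which is from [Li26]. The bound $d^p$ for even $p$ is also in [LWW21]. The upper bound $d^{p/2}\varepsilon^{-4+4/p}$ results from applying [GW18] to a coreset. For even $p$, the for-each bound $d^{p/2}/\varepsilon^2$ follows by applying the Johnson–Lindenstrauss lemma to a quadratic form in $x^{\otimes p/2}$. Quadratic forms themselves are treated in [ACK+16], and constant dimension in [LLW23].

**Coresets.** Sampling by Lewis weights is developed in [BLM89, CP15, WY23]. Lin, Mirrokni and Woodruff [LMW26] give strong coresets for rank-$k$ subspace approximation. For $p>2$ they record $\tilde\Omega(k^{p/2}/\varepsilon+k/\varepsilon^2)$ as the known lower bound on the number of rows. Row counts do not by themselves bound the size of arbitrary data structures, which is our subject.

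## 2 Preliminaries

We write $|x|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|X\|_{L_q}=(\mathbb E|X|^q)^{1/q}$. Constants in $\lesssim$, $O(\cdot)$ and $\Omega(\cdot)$ depend only on $p$. We abbreviate $F=F_A$, and in the upper bounds we discard zero rows.

**Lemma 2.1 (Lewis weights [Lew78, CP15]).** There are weights $w_i\in(0,1]$ with $\sum_iw_i=\operatorname{rank}A$ such that the matrix $\Sigma=\sum_iw_i^{1-2/p}a_ia_i^\top$ satisfies $a_i^\top\Sigma^+a_i=w_i^{2/p}$ for all $i$.

Hölder's inequality, followed by Cauchy–Schwarz, gives
$$(x^\top\Sigma x)^{p/2}\le d^{p/2-1}F(x),\qquad|\langle a_i,x\rangle|^p\le w_i\,d^{p/2-1}F(x).\tag{1}$$
Since $\Sigma\preceq nd\Delta^2I$ and $|a_i|\ge1$, we also have $w_i\ge(nd\Delta^2)^{-p/2}$.

**Lemma 2.2 (Lewis weight sampling [WY23]).** Keep row $i$ independently with probability $\pi_i=\min\{1,\ C\varepsilon^{-2}d^{p/2-1}w_i\log^3(nd/\varepsilon)\}$, where $C$ depends only on $p$, and give its term weight $1/\pi_i$. With probability at least $0.99$, the resulting sum lies in $(1\pm\varepsilon)F(x)$ for all $x$.

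**Lemma 2.3 (Gaussian moments [Pis86]).** Let $\gamma$ be a standard Gaussian vector in $\mathbb R^N$, let $f$ be locally Lipschitz, and let $q\ge2$. Then
$$\|f(\gamma)-\mathbb Ef(\gamma)\|_{L_q}\lesssim\sqrt q\,\big\||\nabla f(\gamma)|\big\|_{L_q}.$$

For fixed $s\ge2$, the norm $\|\cdot\|_s$ is $1$-Lipschitz, so this implies
$$\big\|\|\gamma\|_s\big\|_{L_q}\lesssim N^{1/s}+\sqrt q.\tag{2}$$

We use two more standard facts. A sum of independent $[0,1]$-valued variables with mean $\mu$ is at least $t\ge6\mu$ with probability at most $2^{-t}$. A coordinate $t$ of a uniformly random unit vector in $\mathbb R^d$ satisfies, for fixed $s>0$,
$$\mathbb E|t|^s\lesssim d^{-s/2}.\tag{3}$$

## 3 Proof of Theorem 1.2: Space Upper Bounds

The for-all bound in part 1 follows from Lemma 2.2. We store the sampled rows exactly, and we store their weights up to a factor $1\pm\varepsilon$. For even $p$, storing the integer tensor $\sum_ia_i^{\otimes p}$ gives the bound $\tilde O(d^p)$. We now prove the remaining bounds.

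### 3.1 For-Each Sketches for General $p$

Let $q_j=w_j/\sum_iw_i$. For a sufficiently large constant $C$, set
$$N=\lceil d^{p/2}\rceil,\quad R=\Big\lceil C\log\frac{nd\Delta}{\varepsilon}\Big\rceil,\quad\rho=\frac1{16R},\quad H=R+\frac{6p}{p-2}N^{1-2/p},\quad B=\Big\lceil\frac{32H}{\rho^2}\Big\rceil .$$
We use the smooth step function
$$\chi(z)=\frac{z^{2R}}{1+z^{2R}},\qquad\kappa=\int_0^\infty p\,\chi(z)z^{-p-1}\,dz\ \ge\ \frac12 .$$

For real $c$, we have $|\chi|\le1$ on the complex disc of radius $4\rho$ around $c$. Indeed, if $|c|\le1/2$ then $|z^{2R}|\le1/2$ on the disc, and otherwise $\operatorname{Re}z^{2R}\ge0$ there. By Cauchy's estimates, the Taylor coefficients of $\chi$ at $c$ satisfy
$$|\chi_s(c)|\le(4\rho)^{-s}.\tag{4}$$
Let $\operatorname{clip}$ denote projection onto $[-2\rho,2\rho]$.

> **Algorithm 1: One repetition of the for-each sketch**
>
> *Encoding.*
> 1. For each $i\in[N]$, independently draw an index $I_i\sim q$ and a uniform $u_i\in[0,1]$. Let $s_i$ be $(Nq_{I_i}u_i)^{-1/p}$ rounded down to a multiple of $2^{-R}/N$, or $0$ if $u_i<2^{-R}$. Put $\xi_i=s_ia_{I_i}$.
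> 2. Build $R+1$ batches of $2R+1$ independent tables each. A table assigns to every $i$ a random bucket in $[B]$ and a random sign. It stores these assignments and, for each bucket, the signed sum of its vectors $\xi_i$.
>
> *Query $x$.*
> 1. Each table estimates $z_i:=\langle\xi_i,x\rangle$ by the sign of $i$ times the inner product of $x$ with the bucket of $i$. Let $\hat z_i^{(l)}$ be the median estimate in batch $l\in\{0,\dots,R\}$.
> 2. Put $c_i=\hat z_i^{(0)}$. If $|c_i|<3/8$, let $Y_i=0$. Otherwise let
> $$Y_i=\sum_{s=0}^R\chi_s(c_i)\prod_{l=1}^s\operatorname{clip}\big(\hat z_i^{(l)}-c_i\big).$$
> 3. Return $Y=\sum_iY_i$.

**Lemma 3.1 (A nearly unbiased estimator).** Suppose $F(x)\le4^{-p}$. Then
$$|\mathbb EY-\kappa F(x)|\lesssim NR\,2^{-R},\qquad\mathbb EY^2\lesssim R^2 .$$
Moreover, with probability at least $1-(N+2)2^{-R}$, we have $|c_i-z_i|\le\rho$ for all $i$.

*Proof.* Let $\omega_i=\langle a_{I_i},x\rangle/(Nq_{I_i})^{1/p}$, and let $z_i^\circ=\omega_iu_i^{-1/p}$ be the unrounded version of $z_i$. By the choice of $q$ and (1),
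$$\mathbb E|\omega_i|^p=F(x)/N,\qquad|\omega_i|^p\le F(x)\le4^{-p}.\tag{5}$$

*The ideal estimator.* A change of variables gives
$$\mathbb E\big[\chi(z_i^\circ)\mid\omega_i\big]=|\omega_i|^p\int_{|\omega_i|}^\infty p\,\chi(z)z^{-p-1}dz=|\omega_i|^p\big(\kappa\pm p\,4^{p-2R}\big).$$
Unless $u_i<2^{-R}$, rounding changes $z_i^\circ$ by a relative amount at most $2^{-R}$. Since $|z\chi'(z)|\le R/2$ on the real line, we get
$$\Big|\sum_i\mathbb E\chi(z_i)-\kappa F(x)\Big|\lesssim NR\,2^{-R}.\tag{6}$$

*The tables.* Call $z$ *good* if at most $R$ of its entries satisfy $|z_i|\ge1/4$ and $\sum_i\min\{z_i^2,1\}\le H$. We have $|z_i|\le|z_i^\circ|$. By (5), the count has mean at most $1$, and the sum has mean at most $\frac p{p-2}N^{1-2/p}$. Hence $z$ is good except with probability $2\cdot2^{-R}$.

Fix a good $z$ and an index $i$. In one table, $i$ collides with another entry of modulus above $1$ with probability at most $H/B$. The remaining entries contribute noise of variance at most $H/B$. So the error exceeds $\rho$ with probability at most $2H/(B\rho^2)\le1/16$.

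It follows that the errors $\nu_l=\hat z_i^{(l)}-z_i$ satisfy
$$\Pr[|\nu_l|>\rho]\le2^{2R+1}16^{-(R+1)}\le4^{-R}.$$
Given $z$, they are independent, identically distributed and symmetric. A union bound proves the last claim of the lemma.

*Bias.* By (4), $|Y_i|\le2$ always. Keep $z$ fixed and good, and condition on a value $c_i$ with $|c_i-z_i|\le\rho$.

If $|c_i|<3/8$, then $Y_i=0$ and $\chi(z_i)\le4^{-R}$. Otherwise, let $\mu=\mathbb E\operatorname{clip}(z_i-c_i+\nu_1)$. No clipping occurs when $|\nu_1|\le\rho$, so symmetry gives $|\mu-(z_i-c_i)|\le3\rho\,4^{-R}$. Using independence, (4) and $|\mu|\le2\rho$,
$$\mathbb EY_i=\sum_{s=0}^R\chi_s(c_i)\mu^s=\chi(c_i+\mu)\pm2^{-R}=\chi(z_i)\pm(2^{-R}+4^{-R}).$$
The excluded events add $O(2^{-R})$ for each $i$. Summing over $i$ and applying (6) proves the bias bound.

*Second moment.* Suppose $z$ is good and all $|c_i-z_i|\le\rho$. Then $Y_i\ne0$ forces $|z_i|\ge1/4$, so $|Y|\le2R$. Otherwise $|Y|\le2N$. Thus $\mathbb EY^2\le4R^2+4N^2(N+2)2^{-R}\lesssim R^2$. ∎

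*Proof of Theorem 1.2 (part 1, for-each).*

**Correctness analysis.** We first use six repetitions to find the scale of $F(x)$. Let $M$ be the largest $|c_i|$ among them. If $F(x)=0$, then $M=0$ and we return $0$. Otherwise, since $M$ is homogeneous in $x$, we may analyze it assuming $F(x)=4^{-p}$.

By (5), $\Pr[|z_i^\circ|^p\ge aF(x)]=1/(aN)$ for every $a\ge1$. So the largest of the $6N$ values $|z_i^\circ|^p$ lies in $[F(x),600F(x)]$ except with probability $e^{-6}+0.01$. By Lemma 3.1, with probability at least $0.98$,
$$\tfrac12F(x)^{1/p}\le M\le2\big(600F(x)\big)^{1/p}.$$
In that case $x'=x/(8M)$ satisfies $1\lesssim F(x')\le4^{-p}$.

Now query $O(R^2/\varepsilon^2)$ further independent repetitions at $x'$, and average the values $Y/\kappa$. By Lemma 3.1 and Chebyshev's inequality, the average lies in $(1\pm\varepsilon)F(x')$ with probability at least $0.95$. We return it multiplied by $(8M)^p$.

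**Space complexity analysis.** Every stored coordinate is a multiple of $2^{-R}/N$ of magnitude $2^{O(R)}$, so it takes $O(R)$ bits. A table therefore takes $O(BdR+N\log B)=\tilde O(d^{p/2})$ bits, including its random assignments. There are $\tilde O(\varepsilon^{-2})$ tables in total. ∎

### 3.2 Sketches for Even $p$

The next lemma combines Maurey's sampling argument [Pis81] with the greedy tensor decomposition of [FKKV05]. Call $\alpha e^{\otimes p}$ an *atom* if $|e|=1$ and $|\alpha|\le d$.

**Lemma 3.2 (Few atoms suffice).** Let $T=\sum_ib_i^{\otimes p}$ with $\sum_i|b_i|^p\le d$, and let $s\ge1$ be an integer.

1. Some sum $T'$ of $s$ atoms satisfies $\|T-T'\|_F\le d/\sqrt s$.
2. Some sum $T''$ of at most $2s$ atoms satisfies $|\langle T-T'',y^{\otimes p}\rangle|\le(d/s)|y|^p$ for all $y$.

*Proof.* Let $\mu=\sum_i|b_i|^p$. Draw $e_1,\dots,e_s$ independently, each equal to $b_i/|b_i|$ with probability $|b_i|^p/\mu$. The tensor $T'=\frac\mu s\sum_je_j^{\otimes p}$ has mean $T$, and $\mathbb E\|T-T'\|_F^2\le\mu^2/s$. This proves the first claim.

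For the second, start from $E=T-T'$. While some unit vector $e$ has $|\langle E,e^{\otimes p}\rangle|>d/s$, subtract the atom $\langle E,e^{\otimes p}\rangle e^{\otimes p}$ from $E$. Each step lowers $\|E\|_F^2$ by more than $d^2/s^2$, so there are at most $s$ steps. ∎

*Proof of Theorem 1.2 (part 2).* Round each $w_i^{1-2/p}$ up to a power of two, and let $\tilde\Sigma$ be the resulting version of $\Sigma$. Then $\Sigma\preceq\tilde\Sigma\preceq2\Sigma$. We store $\tilde\Sigma$ exactly, using $\tilde O(d^2)$ bits. This is within budget because $p\ge4$.

Put $y=\tilde\Sigma^{1/2}x$, $\ b_i=(\tilde\Sigma^+)^{1/2}a_i$ and $T=\sum_ib_i^{\otimes p}$. Since $p$ is even, $F(x)=\langle T,y^{\otimes p}\rangle$. Also $\sum_i|b_i|^p\le\sum_iw_i\le d$. By (1), it suffices to achieve additive error $\theta|y|^p$, where
$$\theta=\varepsilon\,2^{-p/2}d^{1-p/2}.$$
Below we store atoms with $O(\log(d/\varepsilon))$ bits per coordinate and coefficient. This changes their sum by at most $\theta/4$ in Frobenius norm.

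**For-all.** Store $T''$ with $s=\lceil2d/\theta\rceil=O(d^{p/2}/\varepsilon)$. The error is at most $\frac34\theta|y|^p$, and the size is $\tilde O(d^{p/2+1}/\varepsilon)$.

**For-each.** Store $T'$ with $s=\lceil d^{(p-1)/2}/\varepsilon\rceil$, and sketch $E=T-T'$ as in [AGMS02]. For a $4$-wise independent sign tensor $\sigma$, the product $\langle\sigma,E\rangle\langle\sigma,y^{\otimes p}\rangle$ has mean $\langle E,y^{\otimes p}\rangle$ and variance at most $2\|E\|_F^2|y|^{2p}$. The average of
$$L=\lceil80d^2/(s\theta^2)\rceil=O(d^{(p+1)/2}/\varepsilon)$$
independent copies therefore has error at most $\frac12\theta|y|^p$ with probability at least $0.9$.

For each copy we store an $O(\log d)$-bit seed and the number $\langle\sigma,E\rangle$ to precision $\theta d^{-p/2}/4$. This rounding adds error at most $\frac14\theta|y|^p$. The total size is $\tilde O(sd+L)=\tilde O(d^{(p+1)/2}/\varepsilon)$. ∎

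## 4 Proof of Theorem 1.3: Space Lower Bounds

We will show that a sketch determines a high-dimensional Gaussian vector up to small error. The following counting lemma turns this into a space bound.

**Lemma 4.1 (Recovering a Gaussian vector takes space).** Let $G$ be a standard Gaussian vector in $\mathbb R^M$. Let $\hat G$ be computed from an $S$-bit string and from randomness that is independent of $G$. If $|\hat G-G|\le\sqrt M/4$ with probability at least $1/2$, then $S\ge M-1$.

*Proof.* Condition on the independent randomness. Then $\hat G$ takes at most $2^S$ values. Any ball of radius $\sqrt M/4$ has Gaussian measure at most
$$(2\pi)^{-M/2}(2\pi e/M)^{M/2}(\sqrt M/4)^M\le2^{-M}.$$
Hence $2^{S-M}\ge1/2$. ∎

### 4.1 Proof of Theorem 1.3

In this section the ambient dimension is $2d$. This affects only constants, since an odd dimension can be padded with a zero column.

**The hard instance.** Fix integers $J\ge1$ and $1\le k,D\le d$. Let $Z=\{\pm1/\sqrt k\}^k$ and $m=|Z|=2^k$. Independently, for all $j\in[J]$ and $z\in Z$, draw:

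- uniformly random *frames* $U_j\in\mathbb R^{d\times k}$ and $W_j\in\mathbb R^{d\times D}$ with orthonormal columns;
- *payloads* $v_{j,z}\sim N(0,I_D/D)$.

The matrix $A$ has the $Jm$ rows
$$a_{j,z}=(U_jz,\ W_jv_{j,z}).$$
The decoder is given the frames for free. With $\phi(t)=|t|^p$, define a symmetric $m\times m$ matrix $K$ and vectors $g_{j,y}\in\mathbb R^D$ by
$$K_{yz}=\phi'(\langle y,z\rangle),\qquad g_{j,y}=\sum_{z\in Z}K_{yz}\,v_{j,z}\qquad(y,z\in Z).$$

The first lemma says that the vectors $g_{j,y}$ retain much of the payload.

**Lemma 4.2 (Spectrum of the kernel).** The matrix $K$ has $r$ eigenvalues of modulus at least $\lambda$ in each of the following cases.

1. $k=1$, with $r=1$ and $\lambda=2p$.
2. $p$ is not even and $k=2\ell+1$ for an odd integer $\ell>p$, with $r\ge m/(k+1)$ and $\lambda\gtrsim\sqrt m\,k^{1/2-p}$.

The second lemma says that a sketch reveals these vectors. In the for-each model, put $D_*=D$. In the for-all model, take $D=d$ and put $D_*=1$.

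**Lemma 4.3 (From queries to payloads).** Let $\tau\in(0,1]$. There is a finite set of queries of norm at most $\sqrt2$, depending only on the frames and of size $2JmD$ in the for-each model, with the following property. From any answers with
$$|Q(x)-F(x)|\le\varepsilon F(x)+2\varepsilon\tag{7}$$
on this set, one can compute vectors $\hat g_{j,y}$ with $|\hat g_{j,y}-g_{j,y}|\le X_{j,y}$. Here $X_{j,y}$ depends only on the instance, and
$$\mathbb EX_{j,y}^2\lesssim m\left(\tau^2+\frac{(J-1)D}{d^p}+\frac{\varepsilon^2mD_*}{\tau^2}\Big(1+\frac{J-1}{d^{p/2}}\Big)^2\right).$$

We prove the two lemmas in Sections 4.2 and 4.3.

*Proof of Theorem 1.3.* Choose $\beta\in(0,1]$ with $\beta^2\le r\lambda^2/m^2$. Let $c>0$ be a small constant depending on $p$, and set $\tau^2=c\beta^2$. Suppose that $J,m\le(d/\varepsilon)^{O(1)}$ and
$$(J-1)D\le c\beta^2d^p,\qquad\varepsilon\sqrt{mD_*}\,\Big(1+\frac{J-1}{d^{p/2}}\Big)\le c\beta^2.\tag{8}$$
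We claim that
$$\mathrm{sc}_{\rm all}\gtrsim JrD,\qquad\mathrm{sc}_{\rm each}\gtrsim\frac{JrD}{\log(d/\varepsilon)},\tag{9}$$
each under the corresponding meaning of $D_*$.

**Discretization.** With probability at least $0.99$ we have $\sum_{j,z}|v_{j,z}|^2\le100Jm$, and then every row has norm at most $11\sqrt{Jm}$. On this event, round $\Gamma A$ entrywise to an integer matrix $\hat A$, where $\Gamma=(d/\varepsilon)^{O(1)}$ is large enough that
$$|\Gamma^{-p}F_{\hat A}(x)-F_A(x)|\le\varepsilon\qquad\text{whenever }|x|\le\sqrt2 .$$
After padding with zero rows, $\hat A$ is a legal input. Correct answers for $\hat A$, divided by $\Gamma^p$, satisfy (7).

A for-all sketch answers all the queries of Lemma 4.3 correctly with probability at least $0.9$. So does the median of $O(\log(JmD))=O(\log(d/\varepsilon))$ independent for-each sketches.

**Decoding.** Let $e_1,\dots,e_r$ be orthonormal eigenvectors of $K$ whose eigenvalues satisfy $|\lambda_s|\ge\lambda$. Define
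$$G_{j,s}=\sqrt D\sum_ze_s(z)\,v_{j,z}=\frac{\sqrt D}{\lambda_s}\sum_ye_s(y)\,g_{j,y}.$$
Together these form a standard Gaussian vector $G$ of dimension $M=JrD$, independent of the frames. Define $\hat G$ by substituting $\hat g$ for $g$ in the last expression. When the answers are correct, Bessel's inequality gives
$$|\hat G-G|^2\le\frac D{\lambda^2}\sum_{j,y}X_{j,y}^2 .$$
By Lemma 4.3 and (8), the right side has expectation $O(c\beta^2JDm^2/\lambda^2)=O(cM)$. For small $c$ this is at most $M/64$. By Markov's inequality, $|\hat G-G|\le\sqrt M/4$ with probability at least $1-0.01-0.1-0.25>1/2$. Lemma 4.1 now gives (9), since any sketch needs at least one bit.

**Parameters for part 1.** Take $k=1$, so that $m=2$, $r=1$ and we may use $\beta=1$. In the for-each model, choose
$$D=\min\Big\{d,\Big\lfloor\frac{c^2}{8\varepsilon^2}\Big\rfloor\Big\},\qquad J=1+\Big\lfloor\min\Big\{\frac{cd^p}{D},\ \frac{cd^{p/2}}{\varepsilon\sqrt{8D}}\Big\}\Big\rfloor .$$
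Then (8) holds, and
$$JD\gtrsim\min\{d^p,\ d^{p/2}\sqrt D/\varepsilon\}\gtrsim\min\{d^p,\ d^{(p+1)/2}/\varepsilon,\ d^{p/2}/\varepsilon^2\}.$$
In the for-all model, choose $D=d$ and $J=1+\lfloor\min\{cd^{p-1},\ cd^{p/2}/(\sqrt8\,\varepsilon)\}\rfloor$. Then (8) holds, and $JD\gtrsim\min\{d^p,\ d^{p/2+1}/\varepsilon\}$.

**Parameters for part 2.** By Lemma 4.2 we may take $\beta=c_1k^{-p}$ for a constant $c_1\in(0,1]$. Let $k\equiv3\pmod4$ be the largest such integer with $\varepsilon2^{k/2}\le\frac12cc_1^2k^{-2p}$. For small $\varepsilon_0$, we have
$$2p+1<k\le2\log_2(1/\varepsilon),\qquad m\gtrsim\varepsilon^{-2}k^{-4p}.$$
The hypothesis on the dimension ensures $k\le d$.

Take $J=1+\lfloor c\beta^2d^{p/2}\rfloor$. Use $D=1$ in the for-each model and $D=d$ in the for-all model. In both cases $D_*=1$, and (8) holds because $d^{p/2+1}\le d^p$. Finally,
$$Jr\gtrsim k^{-2p}d^{p/2}\cdot\frac mk\gtrsim\frac{d^{p/2}}{\varepsilon^2\log^{6p+1}(1/\varepsilon)} .$$
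Substituting into (9) completes the proof. ∎

### 4.2 Proof of Lemma 4.2: Spectrum of the Kernel

For $k=1$ we have $K=p\begin{pmatrix}1&-1\\-1&1\end{pmatrix}$, which proves the first case. For the second, we adapt the Fourier calculation of [LWW21] to the odd function $\psi(t)=\operatorname{sgn}(t)|t|^{p-1}$.

The matrix $K$ is a convolution operator on the cube. Hence each of the $\binom k\ell\ge m/(k+1)$ characters of degree $\ell$ is an eigenvector, with eigenvalue $p\,k^{1-p}m\,\hat\psi$. Here
$$\hat\psi=\mathbb E\big[\psi(\zeta_1+\dots+\zeta_k)\,\zeta_1\cdots\zeta_\ell\big]$$
for independent uniform signs $\zeta_i$. Since $m=2^{2\ell+1}$, it suffices to show $|\hat\psi|\gtrsim2^{-\ell}/\sqrt\ell$.

As $p$ is not even, there is an odd integer $\nu$ with $\nu-2<p-1<\nu$. Let $P$ be the Taylor polynomial of $\sin$ of degree $\nu-2$. By scaling,
$$\int_0^\infty\big(\sin(\omega t)-P(\omega t)\big)\,\omega^{-p}\,d\omega=C_p\,\psi(t)$$
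for a finite constant $C_p$. The choice of $\nu$ makes the integral converge absolutely at both ends.

Substitute $t=\sum_i\zeta_i$, multiply by $\zeta_1\cdots\zeta_\ell$, and take expectations. The polynomial has degree less than $\ell$ and contributes nothing. Because $\ell$ is odd, we obtain
$$|C_p\hat\psi|=\left|\int_0^\infty\sin^\ell\omega\,\cos^{\ell+1}\omega\;\omega^{-p}d\omega\right|=\left|\int_0^\pi\sin^\ell\omega\,\cos^{\ell+1}\omega\sum_{j\ge0}\frac{(-1)^j}{(\omega+j\pi)^p}\,d\omega\right|.$$

On $(0,\pi]$, the alternating sum is at least $\omega^{-p}-(\omega+\pi)^{-p}\gtrsim1$. The trigonometric factor is nonnegative there, and it equals $2^{-\ell}\sin^\ell(2\omega)\cos\omega$. This is $\Omega(2^{-\ell})$ whenever $|\omega-\pi/4|\le1/(4\sqrt\ell)$. So $|C_p\hat\psi|\gtrsim2^{-\ell}/\sqrt\ell$. In particular $C_p\ne0$, and the claim follows. ∎

### 4.3 Proof of Lemma 4.3: From Queries to Payloads

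Fix $j$ and $y$. For a unit vector $\eta\in\mathbb R^D$, consider the two queries
$$x^\pm(\eta)=(U_jy,\ \pm\tau W_j\eta).$$
Index the rows by $i=(j',z)$. Call a row *inner* if $j'=j$ and *outer* otherwise. Put
$$t_i=\langle U_{j'}z,U_jy\rangle,\qquad h_i=\tau\langle W_{j'}v_{j',z},W_j\eta\rangle,$$
so that $F(x^\pm)=\sum_i\phi(t_i\pm h_i)$. For inner rows, $t_i=\langle z,y\rangle$ and $h_i=\tau\langle v_{j,z},\eta\rangle$. Therefore
$$E(\eta):=F(x^+)-F(x^-)-2\tau\langle g_{j,y},\eta\rangle=\sum_i\theta_i(h_i),$$
where
$$\theta_i(h)=\phi(t_i+h)-\phi(t_i-h)-2h\,\phi'(t_i)\,\mathbf 1[i\text{ inner}].$$
Every $\theta_i$ is odd. Since $|t_i|\le1$ and $\phi''(t)=p(p-1)|t|^{p-2}$,
$$|\theta_i'(h)|\lesssim\begin{cases}|h|+|h|^{p-1}&\text{for inner }i,\\ |t_i|^{p-1}+|h|^{p-1}&\text{for outer }i.\end{cases}\tag{10}$$
For an outer row, $t_i$ is distributed as a coordinate of a random unit vector, so (3) applies. This is where we use that different groups lie in nearly orthogonal subspaces.

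By (7), the number $b(\eta)=(Q(x^+)-Q(x^-))/(2\tau)$ satisfies
$$|b(\eta)-\langle g_{j,y},\eta\rangle|\le\delta(\eta):=\frac{|E(\eta)|+\varepsilon F(x^+)+\varepsilon F(x^-)+4\varepsilon}{2\tau}.\tag{11}$$
Write $\Phi=m\big(1+(J-1)d^{-p/2}\big)$. Note that $\Phi\ge1$.

**The for-each model.** Let $\eta$ range over the $D$ standard basis vectors, and take the numbers $b(\eta)$ as the coordinates of $\hat g_{j,y}$. We may then set $X_{j,y}^2=\sum_\eta\delta(\eta)^2$.

Given the frames, the terms $\theta_i(h_i)$ are independent and have mean zero. Hence $\mathbb E[E(\eta)^2]=\sum_i\mathbb E[\theta_i(h_i)^2]$. We bound the summands by integrating (10).

- For an inner row, $h_i\sim N(0,\tau^2/D)$. This gives $\mathbb E\theta_i^2\lesssim\tau^4/D^2$.
- For an outer row, $h_i$ is independent of $t_i$ and is distributed as $\tau|v_{j',z}|$ times an independent coordinate of a random unit vector. All fixed moments of $|v_{j',z}|$ are bounded, so (3) gives $\mathbb E\theta_i^2\lesssim\tau^2d^{-p}$.

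The same moment bounds and Minkowski's inequality give $\|F(x^\pm)\|_{L_2}\lesssim\Phi$. Summing over the $D$ directions,
$$\mathbb EX_{j,y}^2\lesssim m\tau^2+(J-1)mD\,d^{-p}+D\varepsilon^2\Phi^2/\tau^2,$$
as claimed.

**The for-all model.** Here $D=d$. Let $\mathcal N$ be a $\frac12$-net of the unit sphere with $|\mathcal N|\le5^d$. Choose $\hat g_{j,y}$ to minimize $\max_{\eta\in\mathcal N}|\langle\hat g_{j,y},\eta\rangle-b(\eta)|$. By (11) and the net property, we may set $X_{j,y}=4\max_{\eta\in\mathcal N}\delta(\eta)$.

Condition on the frames and put $q=2d$. For any random variables $V_\eta$,
$$\Big\|\max_{\eta\in\mathcal N}|V_\eta|\Big\|_{L_2}\le|\mathcal N|^{1/q}\max_\eta\|V_\eta\|_{L_q}\le\sqrt5\,\max_\eta\|V_\eta\|_{L_q}.\tag{12}$$
So it is enough to bound $q$-th moments for a fixed $\eta$.

The matrices $W_{j'}$ are now orthogonal. Thus $h_i=\tau\gamma_i/\sqrt d$ for a standard Gaussian vector $\gamma\in\mathbb R^{Jm}$. Let $\gamma^{\rm in}$ be its inner part, and let $\vartheta^2=\sum_{i\text{ outer}}|t_i|^{2p-2}$. As a function of $\gamma$, the quantity $E(\eta)$ has mean zero. By (10),
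$$|\nabla_\gamma E|\lesssim\frac\tau{\sqrt d}\left(\vartheta+\frac{\tau}{\sqrt d}\,|\gamma^{\rm in}|+\frac{\tau^{p-1}}{d^{(p-1)/2}}\,\|\gamma\|_{2p-2}^{p-1}\right).$$
Apply Lemma 2.3 and (2), and use $\tau^{p-1}\le\tau\le1$. This gives
$$\frac{\|E(\eta)\|_{L_q}}{\tau}\lesssim\vartheta+\tau\big(\sqrt{m/d}+1\big)+\tau\big(\sqrt{Jm\,d^{1-p}}+1\big)\lesssim\vartheta+\tau\sqrt m+\sqrt{(J-1)m\,d^{1-p}} .$$
Likewise, $F(x^\pm)\lesssim\sum_i|t_i|^p+d^{-p/2}\|\gamma\|_p^p$, so (2) gives
$$\|F(x^\pm)\|_{L_q}\lesssim\sum_i|t_i|^p+Jm\,d^{-p/2}+1 .$$

Neither bound depends on $\eta$. We apply (12) and then average over the frames. By (3) and Minkowski's inequality,
$$\mathbb E\vartheta^2\lesssim(J-1)m\,d^{1-p},\qquad\Big\|\sum_i|t_i|^p\Big\|_{L_2}\lesssim\Phi .$$
Therefore
$$\mathbb EX_{j,y}^2\lesssim m\tau^2+(J-1)m\,d^{1-p}+\varepsilon^2\Phi^2/\tau^2 .$$
This is the claimed bound with $D=d$ and $D_*=1$. ∎

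## 5 Application to Streaming Subspace Embeddings

In the row-arrival model, an algorithm reads the rows of $A$ once. It must then output a matrix $B$ with $\|Bx\|_p^p\in(1\pm\varepsilon)\|Ax\|_p^p$ for all $x$, with probability at least $0.9$. For $p>2$, this can be done in $\tilde O(d^{p/2+1}/\varepsilon^2)$ bits [CP15, WY23]. Wang, Woodruff, Xie and Zhou [WWXZ26] recently sharpened the space bounds for this task and noted that the dependence on $d$ is tight.

**Corollary 5.1 (Space complexity of streaming embeddings).** Under the hypotheses of Theorem 1.3(2), the space complexity of this task is $\tilde\Theta(d^{p/2+1}/\varepsilon^2)$ bits.

*Proof.* The final memory state determines $B$, so it is a for-all sketch of $A$. Theorem 1.3(2) gives the lower bound, and the cited algorithms give the upper bound. ∎

## 6 Conclusions and Future Work

We have determined the space complexity of $\ell_p$ subspace sketches for $p>2$ up to logarithmic factors, in both the for-each and the for-all model. For even $p$ the bounds hold in every dimension. For other $p$ they hold once the dimension is logarithmic in $1/\varepsilon$.

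Several questions remain. We have not optimized the logarithmic factors, and our bounds are not tight for non-even $p$ when $d$ grows more slowly than $\log(1/\varepsilon)$. The greedy step in Lemma 3.2 maximizes a polynomial over the sphere, so we do not claim an efficient construction of the for-all sketch for even $p$. It would be interesting to build a sketch of that size in polynomial time, or in one pass over the rows.
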